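\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim.]}{\end{proof}}

\newcommand{\calB}{\mathcal{B}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tp}{\mathsf{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\leq}{\leqslant}
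\renewcommand{\geq}{\geqslant}

\title{Anderson Localization of Hyperbolic Random Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the eigenvectors of the adjacency matrix, the Laplacian and the random walk matrix of Hyperbolic Random Graphs (HRGs). We prove that if the exponent of the degree distribution is at least $20/7$ then, whatever the average degree, each of these matrices has an orthonormal eigenbasis almost all of whose elements are concentrated on a bounded number of vertices. No random potential is added, and the result covers the bulk of the spectrum. For exponents below $3$ it applies to the giant component, which is an ultra-small world with bounded typical resistances. It follows that quantum walks on the HRG are confined, and that the random walk operator of its local limit has pure point spectrum. We also show that this operator has no absolutely continuous spectrum for every exponent above $11/5$. Our main tool is a deterministic substitute for spectral averaging, in which the number of leaves at a vertex of large degree plays the role of a random potential.

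\medskip

\noindent\textbf{\emph{Keywords---}} Hyperbolic random graph, random walk, Anderson localization, eigenvectors, pure point spectrum, quantum walk.\\
\textbf{\emph{AMS MSC 2020---}} 05C80, 05C50, 60B20, 82B44.
\end{abstract}

\maketitle

\section{Introduction}
The Hyperbolic Random Graph (HRG) of Krioukov et al.~\cite{Krioukov} has become a standard model of complex networks. When its parameter $\alpha$ lies in $(\frac12,1)$ the graph is sparse and clustered, its degrees follow a power law with exponent $2\alpha+1$~\cite{GPP}, it has a giant component~\cite{BFM}, and typical distances in the giant are of order $\log\log n$~\cite{ABF}.

Much is known about the random walk on the giant. Kiwi and Mitsche~\cite{KM} found its spectral gap up to polylogarithmic factors. Kiwi, Schepers and Sylvester~\cite{KSS}, whose work is our starting point, found the orders of the target, hitting and cover times, and proved that the average effective resistance is bounded. The gap, the resistances and the hitting times are all functions of the spectral decomposition of the walk. Yet the most basic question about this decomposition has remained open: are the eigenvectors spread over the graph, or does each of them live on a few vertices? The answer determines whether waves and quantum particles can travel through the network.

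There are good reasons to expect that the eigenvectors are spread out. The giant is a very good electrical conductor, its balls grow doubly exponentially, and its average degree can be as large as we please. For the Erd\H{o}s--R\'enyi graph of large constant average degree, the local limit does have absolutely continuous spectrum~\cite{AB}. We show that the HRG behaves in the opposite way.

\subsection{Main Results}
Let $G$ be a graph with adjacency matrix $A$ and diagonal degree matrix $D$. Throughout, $H(G)$ stands for any fixed one of
\[
A,\qquad D-A,\qquad D^{-1/2}AD^{-1/2}.
\]
The third is the \emph{random walk matrix}. It is conjugate to the transition matrix and has the same eigenvectors as the normalized Laplacian. In it we take $D_{vv}:=1$ if $v$ is isolated.

Given a partition $\calP$ of $V(G)$, the \emph{leak} of a unit vector $\psi$ is $\min_{P\in\calP}\sum_{v\notin P}\psi(v)^2$. Let $\calL_K(G)$ be the least possible sum of the leaks of the vectors in an orthonormal eigenbasis of $H(G)$. Here we minimize over all partitions into parts of size at most $K$, and over all eigenbases in which each vector is supported on one connected component. Clearly $\calL_K(G)\leq |V(G)|$. Our main result concerns the (Poissonized) hyperbolic random graph $\calG_{\alpha,\nu}(n)$, defined in Section~\ref{sec:model}, whose average degree is asymptotically proportional to $\nu$.

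\begin{theorem}\label{thm:main}
For any $\alpha\geq\frac{13}{14}$ and $\nu>0$, and for each of the three matrices,
\[
\lim_{K\to\infty}\limsup_{n\to\infty}\frac1n\,\EE\,\calL_K(\calG_{\alpha,\nu}(n))=0.
\]
\end{theorem}

Thus, if $K(n)\to\infty$ arbitrarily slowly, then with probability tending to $1$ there is an orthonormal eigenbasis in which all but $o(n)$ vectors carry mass $1-o(1)$ on $K(n)$ vertices. For $\frac{13}{14}\leq\alpha<1$ this includes all but a vanishing fraction of the eigenvectors of the giant. Some exceptions are unavoidable, since the constant vector on the giant is an eigenvector of the Laplacian. A choice of basis is involved only because eigenvalues may be multiple.

The next two consequences do not refer to a basis. In the \emph{quantum walk} started at $o$, the probability of being at $v$ at time $t$ is $|e^{\mathrm{i}tH}(o,v)|^2$. The infinite graph $\calG_{\alpha,\nu}(\infty)$ is the local limit of the HRG, see Section~\ref{sec:model}.

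\begin{corollary}\label{cor:main}
Let $\alpha\geq\frac{13}{14}$ and $\nu>0$.
\begin{enumerate}[(i)]
\item If $K(n)\to\infty$, then there is a partition of the vertices of $\calG_{\alpha,\nu}(n)$ into parts of size at most $K(n)$ such that, writing $P(o)$ for the part containing $o$,
\[
\sup_{t\in\RR}\ \frac1n\sum_{o}\sum_{v\notin P(o)}|e^{\mathrm{i}tH}(o,v)|^2\longrightarrow0\qquad\text{in probability.}
\]
\item Almost surely, the random walk operator of $\calG_{\alpha,\nu}(\infty)$ has pure point spectrum.
\end{enumerate}
\end{corollary}

So for $\frac{13}{14}\leq\alpha<1$ the classical walk hits a typical vertex of the giant in $\Theta(n)$ steps~\cite{KSS}, as it does on the complete graph, while the quantum walk stays near its starting point.

We do not prove Theorem~\ref{thm:main} for $\frac12<\alpha<\frac{13}{14}$. In most of that range we can still exclude extended states, in the usual spectral sense.

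\begin{theorem}\label{thm:noac}
For any $\alpha>\frac35$ and $\nu>0$, almost surely the random walk operator of $\calG_{\alpha,\nu}(\infty)$ has no absolutely continuous spectrum.
\end{theorem}

\subsection{Proof Strategy}
Proofs of localization typically average over a potential with a density~\cite{SW}, or use transfer matrices~\cite{CKM,MS}, or assume large disorder or extreme energies. Here the randomness is discrete, edges occur on all length scales, and there is no small parameter. Moreover, leaves and twin vertices create atoms in the spectral distribution, so the usual Wegner estimate is false.

We cut the graph into pieces, most of them of bounded size, and then put the edges back one at a time while following an eigenbasis. In general a single edge may change an eigenbasis of an $N\times N$ matrix by order $N$ in trace norm. We show that if both of its ends carry a binomial number of leaves with about $m$ trials, then the expected change is only $\calO(N\ln m/\sqrt m)$, whatever the rest of the graph is. For this we compare the mass of an eigenvector at a vertex with the local spacing of the spectrum. We control neither quantity, but a counting argument controls their ratio. It is essential that no factor $\ln N$ is lost, since $m$ will be polylogarithmic in $N$.

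The geometry of the HRG lets us use only edges of this kind. A sector with about $L$ vertices is very likely to contain a ray that is crossed only by edges between vertices of degree at least a power of $\ln L$. Restoring all these edges costs $\calO(L(\ln L)^{-21/20})$. The cost per vertex is therefore summable over the dyadic values of $L$, and the eigenbasis of the whole graph stays close to that of the pieces.

\subsection{Related Work}
The closest rigorous results on the HRG are those of~\cite{KM,KSS}; we know of none on its bulk eigenvectors. Localization in geometric and clustered networks has been taken up in the physics literature~\cite{BP,LGSJ}. For sparse random graphs without geometry, localization has been established near the spectral edge, by Alt, Ducatez and Knowles~\cite{ADK} and Hiesmayr and McKenzie~\cite{HM} for Erd\H{o}s--R\'enyi graphs, and by Buc-d'Alch\'e and Knowles~\cite{BdAK} for inhomogeneous and scale-free graphs. See~\cite{Bordenave} for a survey.

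On lattices, localization at every disorder strength has recently been obtained for uniformly distributed potentials, in dimension two~\cite{OpenAI} and in dimension one with power law hopping of exponent above $3/2$~\cite{JS}. Results for discrete potentials include~\cite{BK,CKM,Imbrie,LSZ,MS}. None of these applies to the HRG.

Several ideas below have earlier sources. Decoupling a one-dimensional operator at rare barriers is due to Simon and Spencer~\cite{SS}, and Theorem~\ref{thm:noac} follows their scheme. Merging blocks scale by scale is familiar from hierarchical models~\cite{Kritchevski}. Monotonicity is used as a replacement for a density in~\cite{BK,Imbrie}. The spacing-weighted sum in Lemma~\ref{lem:edge} is of the kind used by Montgomery and Vaughan~\cite{MV}, and Lemma~\ref{lem:luck} is L\"uck's determinant argument~\cite{Luck}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:stability} we prove the two deterministic estimates, and in Section~\ref{sec:cuts} we construct the cuts. Section~\ref{sec:loc} combines them to prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Theorem~\ref{thm:noac} is proved in Section~\ref{sec:noac}, and Section~\ref{sec:conclusion} discusses what remains open.

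\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}
The letters $c,C$ denote positive constants that may change from line to line and depend on $\alpha$ and $\nu$. Any further dependence is shown by a subscript. We take $n$ sufficiently large. Expected sums over points, or pairs of points, of a Poisson process are computed with the Mecke formula~\cite[Theorem~4.4]{LP}.

\subsection{The HRG Model}\label{sec:model}
Let $R:=2\ln(n/\nu)$. The vertices of $\calG:=\calG_{\alpha,\nu}(n)$ are the points of a Poisson process in the hyperbolic plane with intensity, in polar coordinates,
\[
\frac{n}{2\pi}\cdot\frac{\alpha\sinh(\alpha r)}{\cosh(\alpha R)-1}\,\mathrm dr\,\mathrm d\theta,\qquad 0\leq r<R.
\]
Two vertices are adjacent if their hyperbolic distance is less than $R$. For $\alpha>\frac12$ the probability that some vertex has $r<1$ is $\calO(n^{1-2\alpha})$. Since $\calL_K\leq|V|$, by the Cauchy--Schwarz inequality deleting such vertices changes $\EE\calL_K$ by $o(n)$. From now on we restrict the process to $r\geq1$.

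Put $\Lambda:=n/\nu=e^{R/2}$. We describe a vertex by its \emph{position} $x:=\Lambda\theta/(2\pi)$ on the circle $\RR/\Lambda\ZZ$ and its \emph{weight} $w:=e^{(R-r)/2}\in(1,\Lambda)$. Distance on the circle is written $|x-x'|$. In these coordinates the intensity is at most $Cw^{-2\alpha-1}\,\mathrm dx\,\mathrm dw$, and for $w\leq2$ its density converges uniformly to $2\alpha\nu w^{-2\alpha-1}$.

\begin{lemma}\label{lem:adj}
If $u$ and $v$ are adjacent, then $|x_u-x_v|\leq w_uw_v$. If $u\neq v$ and $|x_u-x_v|\leq w_uw_v/8$, then $u$ and $v$ are adjacent.
\end{lemma}
\begin{proof}
Let $\xi:=\pi|x_u-x_v|/\Lambda\in[0,\frac\pi2]$ and $q:=|x_u-x_v|/(w_uw_v)$. By the law of cosines, the hyperbolic cosine of the distance from $u$ to $v$ equals
\[
\cosh(r_u+r_v)\sin^2\xi+\cosh(r_u-r_v)\cos^2\xi .
\]
Since $e^{r_u+r_v}=\Lambda^4/(w_uw_v)^2$, the first term lies between $2q^2e^R$ and $\pi^2q^2e^R$. The second lies between $0$ and $\cosh(R-1)\leq\frac12\cosh R$. Both assertions follow.
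\end{proof}

As $\int_1^\infty w^{-2\alpha}\,\mathrm dw<\infty$, Lemma~\ref{lem:adj} gives $\EE|E(\calG)|=\calO(n)$.

The vertices of $\calG_{\alpha,\nu}(\infty)$ form a Poisson process on $\RR\times(1,\infty)$ of intensity $\frac{2\alpha\nu}{\pi}w^{-2\alpha-1}\,\mathrm dx\,\mathrm dw$, and $u,v$ are adjacent when $|x_u-x_v|<w_uw_v$. This graph is almost surely locally finite. Root it at an extra vertex with position $0$ and weight of density $2\alpha w^{-2\alpha-1}$. Then the ball of any fixed radius around a uniform vertex of $\calG_{\alpha,\nu}(n)$ converges in distribution to the corresponding ball around the root~\cite{FM,HHM}. The \emph{random walk operator} of this graph is the self-adjoint contraction $D^{-1/2}AD^{-1/2}$ on $\ell^2$ of its vertex set.

\subsection{Matrices \& Spectra}
We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. The trace norm is at most the sum of the Euclidean norms of the rows, and likewise for the columns. Eigenvalues are counted with multiplicity.

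Each of our matrices has the form $H(G)=B^{-1/2}MB^{-1/2}$, where $M\in\{A,D-A\}$ and $B$ is the identity or $D$. We put $e_v:=B^{-1/2}\delta_v$, so that $0<\|e_v\|\leq1$. For a subgraph $G'$ of $G$, let $H(G';G)$ be the matrix indexed by $V(G')$ that agrees with $H(G)$ on the diagonal and on the edges of $G'$, and is zero elsewhere. Thus degrees are always computed in $G$, and adding an edge $uv$ to $G'$ changes the matrix by $\pm(e_ue_v^\tp+e_ve_u^\tp)$.

Three eigenvalues need separate treatment. Let $Z:=\{-1,0,1\}$ and, for $0<\eta<\frac12$, let
\[
\Sigma_\eta:=\{\lambda\in\RR \mid \dist(\lambda,Z)\geq\eta,\ |\lambda|\leq1/\eta\},
\]
which is a union of four compact intervals.

\begin{lemma}\label{lem:luck}
For a finite graph $G=(V,E)$, at most $C(|V|+|E|)/\ln(1/\eta)$ eigenvalues of $H(G)$ lie outside $\Sigma_\eta\cup Z$.
\end{lemma}
\begin{proof}
We have $\sum_\lambda|\lambda|=\|H(G)\|_1\leq4|E|$, so at most $4\eta|E|$ eigenvalues exceed $1/\eta$ in modulus. Let $z\in Z$. The lowest nonzero coefficient of the integer polynomial $t\mapsto\det((z+t)B-M)$ is $\det B\cdot\prod_{\lambda\neq z}(z-\lambda)$. Hence $\sum_{\lambda\neq z}\ln|\lambda-z|\geq-\ln\det B\geq-2|E|$. The positive terms of this sum add up to at most $4|E|+|V|$. So at most $(6|E|+|V|)/\ln(1/\eta)$ eigenvalues satisfy $0<|\lambda-z|<\eta$.
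\end{proof}

\section{The Stability of Eigenvectors}\label{sec:stability}
This section is deterministic. For a real symmetric matrix $H$, let $\Pi_\lambda$ be the orthogonal projection onto $\ker(H-\lambda)$, and let $H^{(v)}$ be $H$ with row and column $v$ deleted. For an eigenvalue $\lambda$ and an interval $J$ define
\[
\tau_v(H,\lambda):=\frac{\|\Pi_\lambda e_v\|^2}{\dist(\lambda,\spec H^{(v)})}
\qquad\text{and}\qquad
T_v(H,J):=\sum_{\lambda\in J}\min\{1,\tau_v(H,\lambda)\}.
\]
Here $0/0:=0$, $a/0:=\infty$ for $a>0$, and the sum runs over the eigenvalues with multiplicity. We first show that $T_u$ and $T_v$ control the effect of adding the edge $uv$. We then show that $T_v$ is small for most values of the number of leaves at $v$.

\subsection{Adding an Edge}
Let $I$ be a compact interval. An \emph{$I$-frame} of an $N\times N$ symmetric matrix is an $N\times N$ matrix whose nonzero columns are eigenvectors and form an orthonormal basis of the spectral subspace of $I$.

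\begin{lemma}\label{lem:edge}
Let $H,H'$ be real symmetric $N\times N$ matrices with $H'-H=\pm(e_ue_v^\tp+e_ve_u^\tp)$, where $u\neq v$. Let the interval $J$ contain the $\kappa$-neighbourhood of $I$, and set
\[
T:=T_u(H,J)+T_v(H,J)+T_u(H',J)+T_v(H',J).
\]
For every $I$-frame $\Psi$ of $H$ there is an $I$-frame $\Psi'$ of $H'$ with
\[
\|\Psi'-\Psi\|_1\leq10T+2\sqrt{2N}/\kappa+2.
\]
\end{lemma}
\begin{proof}
Extend the nonzero columns of $\Psi$ to an orthonormal eigenbasis of $H$. The basis vectors that vanish at both $u$ and $v$ are eigenvectors of $H'$ with the same eigenvalues, and we leave them unchanged. Call the others $\psi_1,\psi_2,\dots$, with eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$. Their span $\mathcal U$ contains $e_u$ and $e_v$ and is invariant under $H$ and $H'$. Let $\psi'_1,\psi'_2,\dots$ be an orthonormal eigenbasis of $H'$ on $\mathcal U$, with eigenvalues $\lambda'_1\leq\lambda'_2\leq\cdots$. The matrix $U_{ij}:=\langle\psi_i,\psi'_j\rangle$ is orthogonal, and we choose the signs of the $\psi'_i$ so that $U_{ii}\geq0$.

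The compressions of $H$ and $H'$ to $\mathcal U\cap e_u^\perp$ coincide, and their eigenvalues belong to $\spec H^{(u)}=\spec H'^{(u)}$. By Cauchy interlacing there is therefore a point of $\spec H^{(u)}$ in $[\max\{\lambda_i,\lambda'_i\},\min\{\lambda_{i+1},\lambda'_{i+1}\}]$ for each $i$. The same holds for $v$. Set
\[
g(\lambda):=\max\{\dist(\lambda,\spec H^{(u)}),\ \dist(\lambda,\spec H^{(v)})\}.
\]
It follows that
\begin{equation}\label{eq:sep}
|\lambda-\mu|\geq\max\{g(\lambda),g(\mu)\}\qquad\text{if }\lambda\in\{\lambda_i,\lambda_i'\},\ \mu\in\{\lambda_j,\lambda_j'\}\text{ and }i\neq j.
\end{equation}

Let $t_i:=\tau_u(H,\lambda_i)+\tau_v(H,\lambda_i)$, and define $t'_j$ in the same way from $H'$ and $\lambda'_j$. Call row $i$ \emph{good} if $\lambda_i\in I$ and $t_i\leq1$, and column $j$ \emph{good} if $\lambda'_j\in J$ and $t'_j\leq1$. For a good row we have $0<\langle\psi_i,e_u\rangle^2+\langle\psi_i,e_v\rangle^2\leq t_ig(\lambda_i)$, so $g(\lambda_i)>0$. The analogous upper bound holds for a good column. Now
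\begin{equation}\label{eq:overlap}
(\lambda'_j-\lambda_i)U_{ij}=\langle\psi_i,(H'-H)\psi'_j\rangle .
\end{equation}
So for a good row $i$ and a good column $j\neq i$, the Cauchy--Schwarz inequality gives
\[
U_{ij}^2\leq t_it'_jk_{ij},\qquad\text{where}\quad k_{ij}:=\frac{g(\lambda_i)g(\lambda'_j)}{(\lambda_i-\lambda'_j)^2}.
\]
Fix a good column $j$ with $g(\lambda'_j)>0$. By~\eqref{eq:sep}, the intervals of length $g(\lambda_i)$ centred at the $\lambda_i$, $i\neq j$, have disjoint interiors, and each point $y$ of the $i$-th one satisfies $\frac12g(\lambda'_j)\leq|y-\lambda'_j|\leq\frac32|\lambda_i-\lambda'_j|$. Summing over the good rows $i\neq j$ we get
\begin{equation}\label{eq:colsum}
\sum_{i}k_{ij}\leq\frac94\,g(\lambda'_j)\int_{|y|\geq g(\lambda'_j)/2}\frac{\mathrm dy}{y^2}=9.
\end{equation}
If $g(\lambda'_j)=0$ the sum is zero.

Let $X_{ij}:=U_{ij}$ if $\lambda_i\in I$ and $j\neq i$, and $X_{ij}:=0$ otherwise. We split $X$ into three parts. The first consists of the rows with $\lambda_i\in I$, $t_i>1$ and the columns with $\lambda'_j\in J$, $t'_j>1$; each of these contributes at most $1$ to the trace norm. The second consists of the remaining entries with $\lambda'_j\notin J$. By~\eqref{eq:overlap} it has Hilbert--Schmidt norm at most $\sqrt2/\kappa$, and so trace norm at most $\sqrt{2N}/\kappa$. The third lies in the good rows and good columns. By~\eqref{eq:colsum} the sum of its row norms is at most
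\[
\sum_i\Big(t_i\sum_{j\neq i}k_{ij}t'_j\Big)^{1/2}\leq\frac12\sum_it_i+\frac92\sum_jt'_j,
\]
with all sums over good indices. Altogether $\|X\|_1\leq5T+\sqrt{2N}/\kappa$.

For $\lambda_i\in I$ we have $\psi_i-\psi'_i=\sum_jX_{ij}\psi'_j-(1-U_{ii})\psi'_i$, and
\[
\sum_{i:\lambda_i\in I}(1-U_{ii})\leq\sum_{i:\lambda_i\in I}(1-U_{ii}^2)=\tr(XU^\tp)\leq\|X\|_1 .
\]
So replacing each column $\psi_i$ of $\Psi$ by $\psi'_i$ changes $\Psi$ by at most $2\|X\|_1$ in trace norm. Finally, by interlacing, the sets $\{i\mid\lambda_i\in I\}$ and $\{i\mid\lambda'_i\in I\}$ differ in at most two indices. Erasing the superfluous vectors and writing the missing ones into zero columns gives an $I$-frame of $H'$, at a further cost of at most $2$.
\end{proof}

\subsection{Averaging over Leaves}
Let $G$ be a finite graph, $v$ a non-isolated vertex of $G$, and $G'$ a subgraph containing $v$. Obtain $G_k$ and $G'_k$ by attaching the same $k$ new leaves to $v$ in both graphs, and let $H_k:=H(G'_k;G_k)$.

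\begin{proposition}\label{prop:leaves}
Let $J$ be a compact interval disjoint from $Z$. If $H_m$ has dimension at most $N$, then
\[
\sum_{k=0}^mT_v(H_k,J)\leq C_J\,N\ln(m+2).
\]
\end{proposition}
\begin{proof}
Fix $s\geq1$. Call $(k,\lambda)$ a \emph{bad pair} if $0\leq k\leq m$, $\lambda\in J$ is an eigenvalue of $H_k$, and $\tau_v(H_k,\lambda)>1/s$. We will show that there are at most $C_JsN$ bad pairs, counted with multiplicity. This suffices, because the sum in the statement is then at most
\[
\int_0^1\min\{C_JN/t,\ (m+1)N\}\,\mathrm dt .
\]

Deleting $v$ from $H_k$ leaves the direct sum of a matrix $H^\circ$, which does not depend on $k$, and $k$ copies of the diagonal entry of a leaf, which is $0$ or $1$. Since $\langle e_v,(H_k-z)^{-1}e_v\rangle$ is the $(v,v)$ entry of the inverse of $B^{1/2}(H_k-z)B^{1/2}$, the Schur complement formula gives
\[
\langle e_v,(H_k-z)^{-1}e_v\rangle=\frac1{k\sigma(z)-F(z)},\qquad
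F(z)=a_0+a_1z+\sum_{y\in\spec H^\circ}\frac{c_y}{y-z}.
\]
Here $a_0\in\RR$, $a_1\geq1$ and $c_y\geq0$ do not depend on $k$, and for our three matrices, respectively,
\[
\sigma(z)=\frac1z,\qquad\sigma(z)=\frac z{z-1},\qquad\sigma(z)=\frac1z-z .
\]
In each case $|\sigma|$ and $-\sigma'$ are bounded above and below on $J$ by positive constants. For $\lambda\in J$ we see that $\Pi_\lambda e_v\neq0$ exactly when $F(\lambda)=k\sigma(\lambda)$, and then, by taking the residue,
\begin{equation}\label{eq:residue}
\|\Pi_\lambda e_v\|^2=\frac1{F'(\lambda)+k|\sigma'(\lambda)|}.
\end{equation}
In particular, each $\lambda$ occurs in a bad pair for at most one $k$. Its multiplicity in $H_k$ exceeds its multiplicity in $H^\circ$ by at most one.

Let $\calB$ consist of $\spec H^\circ$, the set $Z$, and one more point on each side of $J$. Then $|\calB|\leq N+5$, and we call the bounded components of $\RR\setminus\calB$ \emph{gaps}. By the last paragraph, the bad pairs with $\lambda\in\calB$ number at most $2N$. In any other bad pair $\lambda$ is a simple eigenvalue lying in a gap. Since $\spec H_k^{(v)}\subseteq\calB$, by~\eqref{eq:residue} it satisfies
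\begin{equation}\label{eq:bad}
\dist(\lambda,\calB)\,\big(F'(\lambda)+k|\sigma'(\lambda)|\big)<s .
\end{equation}
We count the bad pairs with $\lambda$ in the right half of its gap; the left halves are symmetric. For a gap $(b',b)$ let
\[
\calD_b:=\{p\in\ZZ\mid 2^{p+1}\leq b-b'\text{ and }\calB\cap[b+2^p,b+2^{p+1})\neq\emptyset\}.
\]
The following two claims complete the count.

\begin{claim}
The right half of $(b',b)$ contains at most $C_Js(2|\calD_b|+1)$ bad pairs.
\end{claim}
\begin{poc}
The numbers $2^p$ and $2^{p+1}$, $p\in\calD_b$, cut $(0,\frac12(b-b')]$ into at most $2|\calD_b|+1$ intervals. Take two bad pairs $(k_1,\lambda_1)$ and $(k_2,\lambda_2)$ for which $h_i:=b-\lambda_i=\dist(\lambda_i,\calB)$ lie in the same one of these intervals, with $h_1<h_2$. Since $F-k\sigma$ is strictly increasing on the gap, $k_1\neq k_2$. It is thus enough to prove that $|k_1-k_2|\leq C_Js$.

Suppose $b+h\in\calB$ for some $h\in(h_1,h_2)$, and let $2^p\leq h<2^{p+1}$. Then $p\in\calD_b$, so $h_1,h_2\in[2^p,2^{p+1}]$ and $h_2\leq2h_1$. Consequently every $y\in\calB$ satisfies
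\[
|y-\lambda_2|\leq2|y-\lambda_1|\qquad\text{or}\qquad b\leq y\leq b+h_1 .
\]
Indeed, the first inequality is clear if $y\leq b'$ or $y\geq b+h_2$, and for $b+h_1<y<b+h_2$ it follows from $h_2\leq2h_1$. The quantity
\[
\frac1{y-\lambda_1}-\frac1{y-\lambda_2}=\frac{h_2-h_1}{|y-\lambda_1|\,|y-\lambda_2|}
\]
is at most $2h_2/(y-\lambda_2)^2$ in the first case, and at most $1/|y-\lambda_1|\leq2h_1/(y-\lambda_1)^2$ in the second. Multiplying by $c_y$, summing and using~\eqref{eq:bad} gives
\[
0\leq F(\lambda_1)-F(\lambda_2)\leq2h_1F'(\lambda_1)+2h_2F'(\lambda_2)\leq4s .
\]
Also $k_2|\sigma(\lambda_1)-\sigma(\lambda_2)|\leq C_Jh_2k_2|\sigma'(\lambda_2)|\leq C_Js$, again by~\eqref{eq:bad}. The claim now follows from
\[
(k_1-k_2)\sigma(\lambda_1)=F(\lambda_1)-F(\lambda_2)-k_2\big(\sigma(\lambda_1)-\sigma(\lambda_2)\big).\qedhere
\]
\end{poc}

\begin{claim}
The sum of $|\calD_b|$ over all gaps is at most $4|\calB|$.
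\end{claim}
\begin{poc}
Fix $p$. For each gap $(b',b)$ with $p\in\calD_b$ choose $b+h\in\calB$ with $2^p\leq h<2^{p+1}$. The intervals $[b,b+h]$ obtained in this way are disjoint, since each is preceded by a gap of length at least $2^{p+1}$. Each is made up of gaps shorter than $2^{p+1}$. So there are at most $2^{-p}\sum_{\ell<2^{p+1}}\ell$ of them, where $\ell$ runs over the lengths of the gaps. When we sum over $p$, a gap of length $\ell$ contributes $\sum_{2^p>\ell/2}2^{-p}\ell\leq4$.
\end{poc}

Hence there are at most $C_JsN$ bad pairs, as required.
\end{proof}

\section{Cuts Between Vertices of Large Degree}\label{sec:cuts}
In this section and the next $\alpha\geq\frac{13}{14}$, so the intensity is at most $Cw^{-20/7}\,\mathrm dx\,\mathrm dw$. We first set aside some leaves, whose randomness is kept for Proposition~\ref{prop:leaves}. We then use the rest of the graph to decide where to cut.

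\subsection{Free Leaves}
For $0\leq j<\lfloor\Lambda/10\rfloor$ call $S_j:=[10j,10j+1]\times(1,2]$ a \emph{slot}. The vertices outside the slots form the \emph{skeleton}. The slot $S_j$ is \emph{private} to a skeleton vertex $v$ if
\begin{enumerate}[(a)]
\item $w_v\geq16$ and $|x_v-10j|\leq w_v/16$,
\item no skeleton vertex $u\neq v$ has $|x_u-10j|\leq3w_u$, and
\item $S_j$ contains at most one vertex.
\end{enumerate}
A slot is private to at most one vertex. Let $m(v)\leq w_v$ be the number of slots private to $v$, with $m(v):=0$ outside the skeleton. By Lemma~\ref{lem:adj}, vertices in different slots are not adjacent, and a vertex in a slot private to $v$ has $v$ as its only neighbour. We call such a vertex a \emph{free leaf}. The graph induced by all other vertices is the \emph{core}.

Let $\calF$ be the $\sigma$-field generated by the skeleton, the set of private slots, and the vertices in the remaining slots. It determines the core and all the $m(v)$. Given $\calF$, the private slots are occupied independently with probability $\mu/(1+\mu)$, where $\mu=\Theta(1)$ is the expected number of vertices in a slot. So the numbers $k(v)$ of free leaves at the vertices $v$ are conditionally independent and binomial, and
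\begin{equation}\label{eq:binom}
\max_k\PP(k(v)=k\mid\calF)\leq C/\sqrt{m(v)} .
\end{equation}

\begin{lemma}\label{lem:slots}
If a skeleton vertex $v$ of weight $w$ is added at a given position, then $\PP(m(v)<cw)\leq Cw^{-6/7}$. The same bound holds if we condition on a given region containing no other skeleton vertex.
\end{lemma}
\begin{proof}
We use only the upper bound on the intensity of the skeleton, which the conditioning preserves. We may assume that $w$ is large, so that $\Theta(w)$ indices $j$ satisfy (a). For these let $Y_j$ be the indicator of (b) and (c). The region in (b) has bounded measure, so $\EE Y_j\geq c$. For two slots at distance $d$, the covariance of their indicators is at most the measure of the intersection of their regions. This is at most $C\int_{d/6}^\infty y^{1-20/7}\,\mathrm dy\leq Cd^{-6/7}$. So $m(v)=\sum_jY_j$ has mean $\Omega(w)$ and variance $\calO(w^{2-6/7})$, and Chebyshev's inequality applies.
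\end{proof}

\subsection{Existence of Cheap Cuts}
A \emph{cut} is a point $10j+5$ of the circle with $0\leq j<\lfloor\Lambda/10\rfloor$. An edge \emph{crosses} a cut if the cut lies on the shorter arc between the positions of its ends. Let $\phi(m):=\ln(m+2)/\sqrt m$, with $\phi(0):=\infty$. The \emph{cost} of a cut $x$ is the $\calF$-measurable quantity
\[
\Gamma(x):=\min\Big\{1,\ \sum_{uv}\big(\phi(m(u))+\phi(m(v))\big)\Big\},
\]
where the sum is over the edges of the core that cross $x$.

\begin{lemma}\label{lem:cheap}
There is a constant $L_0$ such that for every arc $Q$ of length $L\in[L_0,\Lambda]$,
\[
\EE\Big(\min_{\text{cuts }x\in Q}\Gamma(x)\Big)\leq C(\ln L)^{-21/20}.
\]
\end{lemma}
\begin{proof}
Let $W:=(c_0\ln L)^7$. Call a cut $x$ \emph{clear} if no skeleton vertex lies in
\[
\Omega_x:=\{(y,w)\mid w\leq W^{7/5},\ |y-x|\leq2w\min\{w,W\}\}.
\]
This region has measure at most $C\int_1^\infty w^{1-20/7}\min\{w,W\}\,\mathrm dw\leq CW^{1/7}$. We fix the constant $c_0$ so small that each cut is clear with probability at least $L^{-1/2}$.

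Condition on $x$ being clear; this only lowers the intensity. Let $\mathcal E_1$ be the event that some skeleton vertex $u$ has $w_u>W^{7/5}$ and $|x_u-x|\leq2w_u^{12/7}$. Let $\mathcal E_2$ be the event that some skeleton vertex $u$ has $w_u>W$, $|x_u-x|\leq w_u^{12/5}$ and $m(u)<cw_u$, with $c$ as in Lemma~\ref{lem:slots}. By the Mecke formula and that lemma, the conditional probability of $\mathcal E_1\cup\mathcal E_2$ is at most
\[
C\int_{W^{7/5}}^\infty w^{\frac{12}7-\frac{20}7}\,\mathrm dw+C\int_W^\infty w^{\frac{12}5-\frac{20}7-\frac67}\,\mathrm dw\leq CW^{-1/5}+CW^{-11/35}.
\]

Suppose that neither event occurs. Then no skeleton vertex $u$ has $|x_u-x|\leq2w_u$, so by Lemma~\ref{lem:adj} no edge with an end in a slot crosses $x$. Let $uv$ be a crossing edge with $w_v\leq w_u$. Both ends are within distance $w_uw_v$ of $x$. If $w_u\leq W^{7/5}$, then $w_v>W$ because $x$ is clear. If $w_u>W^{7/5}$, then $w_v>w_u^{5/7}$ because $\mathcal E_1$ fails. In both cases
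\[
W<w_v\leq w_u\leq w_v^{7/5}.
\]
Both ends are therefore within distance $w_v^{12/5}$ of $x$. As $\mathcal E_2$ fails, $m(u)$ and $m(v)$ are at least $cw_v$. Since $\phi(m)\leq Cm^{-69/140}$, the edge contributes at most $Cw_v^{-69/140}$ to $\Gamma(x)$. The expected sum of these bounds over all pairs of vertices with such weights and positions is at most
\[
C\int_W^\infty\int_w^{w^{7/5}}(ww')^{2-\frac{20}7}\,w^{-\frac{69}{140}}\,\mathrm dw'\,\mathrm dw\leq CW^{\frac17+\frac15-\frac{69}{140}}=CW^{-3/20}.
\]
We conclude that $\EE(\Gamma(x)\mid x\text{ is clear})\leq CW^{-3/20}\leq C(\ln L)^{-21/20}$.

For large $L$ we can fix at least $L^{5/6}$ cuts in $Q$ whose regions $\Omega_x$ are disjoint. Let $Y$ be the number of them that are clear. It is a sum of independent indicators with $\EE Y\geq L^{1/3}$, so $\PP(Y<\frac12\EE Y)\leq4L^{-1/3}$. Bounding a minimum by an average,
\[
\min_{x\in Q}\Gamma(x)\leq\one_{\{Y<\frac12\EE Y\}}+\frac2{\EE Y}\sum_x\Gamma(x)\one_{\{x\text{ is clear}\}},
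\]
where the sum is over the fixed cuts. Taking expectations finishes the proof.
\end{proof}

\subsection{A Hierarchy of Cuts}\label{sec:hierarchy}
Fix a large constant $L_*\geq L_0$. For each $j\geq0$ with $2^{-j}\Lambda\geq L_*$, divide the circle dyadically into $2^j$ arcs of length $2^{-j}\Lambda$, said to be of \emph{level} $j$. In each such arc $Q$ let $x_Q$ be the first cut of least cost. For $j\geq3$ let $\widehat Q$ be the union of the level $j-1$ arc containing $Q$ and its two neighbours. For $j\leq2$ let $\widehat Q$ be the whole circle. In both cases $\widehat Q$ is at most six times as long as $Q$. Define the $\calF$-measurable quantities
\[
N_Q:=\sum_{\substack{v\text{ in the core}\\ x_v\in\widehat Q}}\big(1+m(v)\big)
\qquad\text{and}\qquad
\Xi:=\sum_QN_Q\,\Gamma(x_Q),
\]
the last sum being over the arcs of all levels.

\begin{lemma}\label{lem:total}
There is a constant $C_1$ such that $\EE(N_Q\one_{\{N_Q>C_1L\}})\leq CL^{1/7}$ for each arc $Q$ of length $L$. Moreover, $\EE\,\Xi\leq Cn(\ln L_*)^{-1/20}$. The constants do not depend on $L_*$.
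\end{lemma}
\begin{proof}
The slots private to vertices of weight at most $L$ in $\widehat Q$ lie within distance $L/16$ of $\widehat Q$, so there are at most $L$ of them. Hence $N_Q\leq Y+L+Y'$, where $Y$ is the number of vertices with position in $\widehat Q$ and $Y'$ is the total weight of those among them with weight above $L$. Here $Y$ is Poisson with mean $\calO(L)$, and $\EE Y'\leq CL\int_L^\infty w^{1-20/7}\,\mathrm dw\leq CL^{1/7}$. For $C_1$ large it follows that
\[
\EE\big(N_Q\one_{\{N_Q>C_1L\}}\big)\leq2\EE\big(N_Q-\tfrac12C_1L\big)_+\leq C+2\EE Y'\leq CL^{1/7}.
\]
As $\Gamma\leq1$, Lemma~\ref{lem:cheap} now gives $\EE(N_Q\Gamma(x_Q))\leq CL(\ln L)^{-21/20}$. There are $\Lambda/L$ arcs of length $L$, so
\[
\EE\,\Xi\leq C\Lambda\sum_{i\geq0}(\ln L_*+i\ln2)^{-21/20}\leq Cn(\ln L_*)^{-1/20}.\qedhere
\]
\end{proof}

\section{Localization}\label{sec:loc}
Let $\calG_*$ be obtained from $\calG$ by deleting every edge of the core that crosses some $x_Q$. Edges at free leaves are never deleted. Put $H:=H(\calG)$ and $H_*:=H(\calG_*;\calG)$. We first compare the eigenvectors of these two matrices, and then deduce the main results.

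\subsection{Restoring the Edges}
We index both the rows and the columns of a frame by the vertices. A frame is \emph{adapted} to a graph if it is block diagonal with respect to the connected components of that graph.

\begin{proposition}\label{prop:restore}
We have $\rank(H-H_*)\leq2\Xi$. Moreover, for each compact interval $I$ disjoint from $Z$ there are $I$-frames $\Psi_*$ of $H_*$ and $\Psi$ of $H$, adapted to $\calG_*$ and $\calG$ respectively, such that
\[
\EE\big(\|\Psi-\Psi_*\|_1\mid\calF\big)\leq C_I\,\Xi .
\]
\end{proposition}
\begin{proof}
Let $J$ be a closed $\kappa$-neighbourhood of $I$ disjoint from $Z$, and start from any adapted $I$-frame $\Psi_*$ of $H_*$. We withdraw the cuts $x_Q$ one at a time, in order of decreasing level. When $x_Q$ is withdrawn we restore the deleted edges that cross no remaining cut; all of them cross $x_Q$. The resulting sequence of edge sets is $\calF$-measurable. At every stage we keep an $I$-frame of the current matrix, adapted to the current graph.

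Consider the step at which $x_Q$ is withdrawn. The cuts of the preceding level are still present. So the components that contain restored edges have all their core vertices in $\widehat Q$. Together they have at most $N_Q$ vertices, whichever private slots are occupied. We change the frame only on these components.

If $\Gamma(x_Q)=1$, take arbitrary $I$-frames on them. The frame changes by at most $2N_Q$ in trace norm, and the change of the matrix has rank at most $N_Q$.

If $\Gamma(x_Q)<1$, restore the edges one by one in an $\calF$-measurable order. For each edge $uv$ apply Lemma~\ref{lem:edge} to the component containing it, once it is restored. To bound a term $T_v$ in that lemma, condition on $\calF$ and on the free leaves at all vertices other than $v$. The matrix is then $H_{k(v)}$ for a family $(H_k)$ as in Proposition~\ref{prop:leaves}, with $m=m(v)$ and $N=N_Q$. By that proposition and~\eqref{eq:binom}, the conditional expectation of $T_v$ is at most $C_IN_Q\phi(m(v))$. The same holds for $u$. Since $N_Q\geq m(v)\geq1$ we also have
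\begin{equation}\label{eq:absorb}
1\leq\sqrt{N_Q}\leq N_Q\,\phi(m(v)),
\end{equation}
which absorbs the other two terms of Lemma~\ref{lem:edge}. Summing over the edges, the expected change of the frame given $\calF$ is at most $C_IN_Q\Gamma(x_Q)$. Each edge is a perturbation of rank two, so by~\eqref{eq:absorb} the change of the matrix has rank at most $2N_Q\Gamma(x_Q)$.

Both assertions follow by summing over $Q$.
\end{proof}

\subsection{Localization of the Eigenvectors}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $\eta\in(0,\frac12)$ and $L_*$. We build an eigenbasis of $H$ and first bound its total leak with respect to the partition into components of $\calG_*$.

\emph{Eigenvalues in $\Sigma_\eta$.} For each of the four intervals $I$ of $\Sigma_\eta$ use the nonzero columns of the frame $\Psi$ from Proposition~\ref{prop:restore}. Every column of $\Psi_*$ is supported on one component of $\calG_*$. So the total leak of these vectors is at most $\|\Psi-\Psi_*\|_2^2\leq2\|\Psi-\Psi_*\|_1$.

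\emph{Eigenvalues in $Z$.} Let $z\in Z$ and work on one component of $\calG$, on which $H-H_*$ has rank $\rho$, say. The dimensions of $\ker(H_*-z)$ and $\mathcal U:=\ker(H-z)$ differ by at most $\rho$. We can therefore choose between $\dim\mathcal U-\rho$ and $\dim\mathcal U$ orthonormal vectors in $\ker(H_*-z)$, each supported on one component of $\calG_*$. Let $\mathcal U_*$ be their span. The subspace $\mathcal U_*\cap\ker(H-H_*)$ lies in $\mathcal U$ and has codimension at most $\rho$ in $\mathcal U_*$. Extend the identity on this subspace to an isometry from $\mathcal U_*$ into $\mathcal U$. Its squared Hilbert--Schmidt distance from the identity on $\mathcal U_*$ is at most $4\rho$, so the images of the chosen vectors have total leak at most $4\rho$. At most $\rho$ further vectors complete them to an orthonormal basis of $\mathcal U$. Summing over components and over $z$, the total leak is at most $15\rank(H-H_*)\leq30\Xi$.

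\emph{Other eigenvalues.} Choose any orthonormal eigenvectors supported on components of $\calG$. Each has leak at most $1$, and by Lemma~\ref{lem:luck} their expected number is at most $Cn/\ln(1/\eta)$.

Finally let $K:=2C_1L_*$, and split each component of $\calG_*$ with more than $K$ vertices into singletons. The total mass of an orthonormal basis on a set equals the size of the set. So the total leak grows by at most the number of vertices in these components. If a component has a core vertex in an arc $Q$ of the last level, of length $L\in[L_*,2L_*)$, then all its core vertices lie in $\widehat Q$. The number in question is thus at most the sum of $N_Q\one_{\{N_Q>C_1L\}}$ over such arcs. By Lemma~\ref{lem:total} its expectation is at most $CnL_*^{-6/7}$. Collecting the bounds, and using Lemma~\ref{lem:total} once more,
\[
\limsup_{n\to\infty}\frac1n\,\EE\,\calL_K(\calG)\leq\frac{C_\eta}{(\ln L_*)^{1/20}}+\frac C{\ln(1/\eta)}+\frac C{L_*^{6/7}} .
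\]
Let $L_*\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Quantum Walks \& Pure Point Spectrum}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Take a partition $\calP$ and a basis that attain $\calL_K:=\calL_K(\calG)$, and assign each basis vector to a part that attains its leak.

(i) Let $\Theta_P$ be the projection onto the span of the vectors assigned to $P$, and let $\one_P$ be the coordinate projection onto $P$. Then $\sum_P\|\Theta_P-\one_P\|_2^2=2\calL_K$. The unitary matrix $e^{\mathrm itH}$ commutes with each $\Theta_P$, so for every $t$,
\[
2\sum_o\sum_{v\notin P(o)}|e^{\mathrm itH}(o,v)|^2=\sum_P\big\|[e^{\mathrm itH},\one_P-\Theta_P]\big\|_2^2\leq8\calL_K .
\]
Since $\calL_K$ is non-increasing in $K$, Theorem~\ref{thm:main} gives $\EE\calL_{K(n)}=o(n)$, and the assertion follows.

(ii) Let $H$ be the random walk matrix and let $\mu_o$ be its spectral measure at $\delta_o$. For a probability measure $\mu$ on $[-1,1]$ and an integer $K$, let $a_K(\mu)$ be the total mass of the $2K$ largest atoms of $\mu$. At most $2K$ vectors of leak at most $\frac12$ are assigned to any one part. Counting only the atoms produced by these vectors, we get $\sum_oa_K(\mu_o)\geq|V(\calG)|-2\calL_K$.

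Each moment of $\mu_o$ is determined by a ball around $o$. So for uniform $o$, the measure $\mu_o$ converges in distribution to the spectral measure $\mu_\infty$ at the root of $\calG_{\alpha,\nu}(\infty)$. The function $a_K$ is upper semicontinuous for weak convergence: pass to a subsequence along which the locations of the atoms converge, and apply the portmanteau theorem. Hence
\[
\EE\,a_K(\mu_\infty)\geq1-2\limsup_{n\to\infty}\EE\big(\calL_K/|V(\calG)|\big).
\]
As $|V(\calG)|/n\to1$ in probability, the right-hand side tends to $1$ with $K$ by Theorem~\ref{thm:main}. So $\mu_\infty$ is almost surely purely atomic. By the Mecke formula, almost surely the same holds at every vertex of the unrooted graph, which is the assertion.
\end{proof}

\section{Absence of Absolutely Continuous Spectrum}\label{sec:noac}
In this section $\alpha>\frac35$ and $H$ is the random walk operator of $\calG_{\alpha,\nu}(\infty)$. We show that at suitable points the coupling between the two half-lines has arbitrarily small trace norm. We use a theorem of Chazelle and Welzl~\cite{CW}: any $b$ points in the plane can be ordered so that every half-plane meets them in a union of $\calO(\sqrt b)$ intervals.

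\begin{lemma}\label{lem:halfplane}
Let $\delta>0$, and let $V_-$ and $V_+$ be finite sets of vertices with negative and positive positions, respectively. Then
\[
\|\one_{V_-}H\one_{V_+}\|_1\leq C_\delta\prod_{\pm}|V_\pm|^{\frac18+\delta}\Big(\sum_{v\in V_\pm}\frac1{D_{vv}}\Big)^{1/2}.
\]
\end{lemma}
\begin{proof}
By symmetry assume that $1\leq b:=|V_+|\leq|V_-|$. A vertex $u\in V_-$ is adjacent to $v\in V_+$ exactly when the point $(x_v,w_v)$ lies in the half-plane $\{(x,w)\mid x<x_u+w_uw\}$. Order $V_+$ as above. The neighbourhood of $u$ in $V_+$ is then a disjoint union of $\calO(\sqrt b\ln(2b))$ dyadic intervals of indices, and each $v$ lies in $\calO(\ln(2b))$ dyadic intervals. So $A_{uv}=\langle p_u,q_v\rangle$ for zero-one vectors indexed by the dyadic intervals, with
\[
\max_u\|p_u\|\cdot\max_v\|q_v\|\leq Cb^{1/4}\ln(2b)\leq C_\delta(|V_-||V_+|)^{\frac18+\delta}.
\]
Our matrix is the product of the matrix with rows $p_u/\sqrt{D_{uu}}$ and the matrix with columns $q_v/\sqrt{D_{vv}}$. The lemma follows from $\|XY\|_1\leq\|X\|_2\|Y\|_2$.
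\end{proof}

For $x\in\RR$ let $K_x$ be the block of $H$ whose rows are the vertices to the left of $x$ and whose columns are the vertices to the right of $x$.

\begin{lemma}\label{lem:smallcut}
For every $\varepsilon>0$ we have $\PP(\|K_0\|_1<\varepsilon)>0$.
\end{lemma}
\begin{proof}
Let $W\geq2$ be a power of two. The region $\{(x,w)\mid |x|\leq w\min\{w,W\}\}$ has finite measure because $\alpha>\frac12$. Condition on the event, of positive probability, that it is empty. Then both ends of every edge across $0$ have weight above $W$, since otherwise the heavier end would lie in the region.

For powers of two $s,t\geq W$, let $V_-$ and $V_+$ be the sets of vertices in $(-4st,0)\times(s,2s]$ and $(0,4st)\times(t,2t]$. Then $K_0$ is the sum over $s,t$ of the blocks $\one_{V_-}H\one_{V_+}$. For $v\in V_\pm$ let $d^*(v)$ count the vertices of weight at most $2$ that lie within distance $w_v$ of $v$, on the side facing away from $0$. These are neighbours of $v$. As $|x_v|>W^2\geq4$, the conditioning does not affect them. So for a vertex $v$ at a given point, $d^*(v)$ is Poisson with mean $cw_v$, and $\EE(1+d^*(v))^{-1}\leq C/w_v$.

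Put $Y_\pm:=\sum_{v\in V_\pm}2/(1+d^*(v))$, which bounds $\sum_{v\in V_\pm}1/D_{vv}$. By the Mecke formula,
\[
\EE|V_-|\leq Cs^{1-2\alpha}t\qquad\text{and}\qquad\EE Y_-\leq Cs^{-2\alpha}t,
\]
and the same holds on the right with $s$ and $t$ exchanged. For $p:=\frac18+\delta\leq\frac12$, the Cauchy--Schwarz and Jensen inequalities give $\EE(|V_\pm|^pY_\pm^{1/2})\leq(\EE|V_\pm|)^p(\EE Y_\pm)^{1/2}$. The two sides of $0$ are independent, so by Lemma~\ref{lem:halfplane} the conditional expectation of $\|K_0\|_1$ is at most
\[
C_\delta\sum_{s,t\geq W}(st)^{(2-2\alpha)(\frac58+\delta)-\frac12}.
\]
Since $\alpha>\frac35$, the exponent is negative for small $\delta$. The sum then tends to $0$ as $W\to\infty$, and Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noac}]
The Poisson process is ergodic under integer translations. By Lemma~\ref{lem:smallcut}, almost surely there is an increasing sequence of integers $(x_j)_{j\in\ZZ}$ with $\|K_{x_j}\|_1<2^{-|j|}$. Let $P_j$ be the projection onto the finitely many vertices with position in $(x_{j-1},x_j)$. Then
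\[
H-\sum_jP_jHP_j=\sum_j\big(P_jK_{x_j}+K_{x_j}^\tp P_j\big)
\]
is trace class. The operator $\sum_jP_jHP_j$ is a direct sum of finite matrices, so it has pure point spectrum. By the Kato--Rosenblum theorem~\cite[Theorem~XI.8]{RS}, self-adjoint operators that differ by a trace class operator have unitarily equivalent absolutely continuous parts. Hence that of $H$ is trivial.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}
We have shown that a scale-free, ultra-small network can conduct well classically and yet have almost all of its eigenvectors localized, with no disorder other than that of the graph itself.

We expect Theorem~\ref{thm:main} to hold for all $\alpha>\frac12$, and do not believe that $\frac{13}{14}$ or $\frac35$ marks a transition. The first number comes from two features of the proof. The leaves at a vertex of weight $w$ fluctuate only by $\sqrt w$, and we add up the costs of the crossing edges without using any cancellation among them. Reaching $\alpha$ close to $\frac12$ seems to require information on the regularity of the spectral distribution, which our argument avoids.

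We have not determined how fast the eigenvectors decay, nor how many of them are extended. It would also be interesting to know whether the local eigenvalue statistics are Poisson away from the atoms, and what happens in higher-dimensional versions of the model, where no comparably cheap cuts are available.

\end{document}
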